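\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[noend]{algpseudocode}
\usepackage{algorithm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\tO}{\tilde{O}}
\DeclareMathOperator{\Ex}{Ex}
\DeclareMathOperator{\Def}{Def}

\begin{document}

\title{A Faster Strongly Polynomial Algorithm for\\ Minimum Cost Flow in Dense Networks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a randomized strongly polynomial algorithm for minimum cost flow that always returns an exact optimum and uses $\tO((mn)^{5/4})$ operations in expectation, on networks with $n$ nodes and $m=O(n^2)$ arcs.
For $m\ge n^{5/3+\Omega(1)}$, this improves on Orlin's 1988 bound $O(m\log n\,(m+n\log n))$ by a polynomial factor; in the densest case, the exponent of $n$ drops from $4$ to $3.75$.
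With real costs and polynomially bounded integer capacities and demands, we obtain $\tO(m^{3/2}n^{1/2})$.
As in the generalized flow algorithm of Olver and V\'egh, one can give up primal feasibility, provided the dual solution stays \emph{safe}. We show that a quantitative form of safety survives random changes to the network, for all dual solutions at once.
\end{abstract}

\section{Introduction}
An instance of the minimum cost flow problem consists of a directed graph $G=(V,E)$, a demand at every node, and a capacity and a cost on every arc. The task is to meet the demands as cheaply as possible within the capacities.
The problem contains shortest paths, maximum flow, assignment and transportation as special cases; see~\cite{amo} for its many applications.

Let $n$ be the number of nodes and $m$ the number of arcs.
Edmonds and Karp~\cite{EK} gave the first polynomial algorithm, by scaling the capacities. They asked for an algorithm whose number of arithmetic operations depends on $n$ and $m$ only.
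Tardos~\cite{Tardos} found such a \emph{strongly polynomial} algorithm in 1985. Faster ones soon followed, among them those of Fujishige~\cite{Fujishige} and of Galil and Tardos~\cite{GT}.
In 1988, Orlin~\cite{Orlin} reached
\[
O(m\log n\,(m+n\log n)).
\]
This is $O(n^4\log n)$ on dense networks, for example for the capacitated transportation problem. To our knowledge, it has remained the best strongly polynomial bound for general networks, whether or not randomization is allowed.

We show that Orlin's bound can be beaten by a polynomial factor. Our algorithm performs $\tO((mn)^{5/4})$ operations in expectation,\footnote{Throughout, $\tO(\cdot)$ suppresses factors polylogarithmic in $n$.} which is $\tO(n^{3.75})$ on dense networks.
It is combinatorial: its building blocks are shortest paths, maximum flows, and Orlin's algorithm on smaller instances.
The result has two limitations. The running time bound holds only in expectation, and there is no gain when $m\le n^{5/3}$.
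If the capacities and demands are polynomially bounded integers, with the costs still arbitrary, we obtain $\tO(m^{3/2}n^{1/2})$. This is a polynomial gain for all $m\ge n^{1+\Omega(1)}$.

Our approach resembles the generalized flow algorithm of Olver and V\'egh~\cite{OV}.
They do not maintain a feasible flow. Their invariant is that the dual solution is \emph{safe}, meaning that some feasible flow is complementary to it. The integral flow held by the algorithm is merely a proxy for that flow.
Infeasible flows are of course standard in scaling algorithms for minimum cost flow. What we share with~\cite{OV}, whose terminology we adopt, is the kind of invariant. We pass only a dual solution from one step to the next, and measure how far it is from being safe.
This quantity is a maximum over cuts, and it depends on the dual solution only through the signs of the reduced costs. There are just $m^{O(n)}$ sign patterns. We can therefore round capacities and discard arcs at random, and control the effect on all dual solutions by a union bound.
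Section~\ref{sec:overview} explains this in more detail and lists the ideas that we borrow.

\paragraph{The context of strongly polynomial running times.}
For integer data, minimum cost flow can be solved in $m^{1+o(1)}$ time up to factors polylogarithmic in the largest capacity and cost~\cite{Chen,Brand}. Because of these factors, such bounds are not strongly polynomial.
At the other end of the spectrum, general linear programming was shown in 2026 to be solvable in strongly polynomial time (OpenAI; see~\cite{LP} and the account given there), but with polynomials of far higher degree than those discussed here.

Strongly polynomial bounds have improved for special cases of minimum cost flow.
Orlin~\cite{Orlin13} completed an $O(mn)$ bound for maximum flow, and Dadush, Orlin, Sidford and V\'egh~\cite{DOSV} went further for structured networks.
For shortest paths with negative real weights, Fineman~\cite{Fineman} broke the $O(mn)$ bound of Bellman and Ford with a randomized algorithm, starting a series of improvements.
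Each of these problems has only one kind of numerical data. In minimum cost flow, both the capacities and the costs may be spread over arbitrarily many orders of magnitude. We use none of the results mentioned in this discussion.

\medskip
Section~\ref{sec:prelim} states the results and collects the basic lemmas. The algorithm is given in Section~\ref{sec:alg} and analysed in Section~\ref{sec:analysis}, under two assumptions that are removed in Section~\ref{sec:assumptions}. Section~\ref{sec:conclusion} lists some open questions.

\section{Problem and preliminaries}\label{sec:prelim}
Let $(V,E)$ be a connected directed graph without loops, with $n=|V|\ge 2$ and $m=|E|=O(n^2)$. Parallel arcs are allowed.
For $Z\subseteq V$, the sets of arcs entering and leaving $Z$ are $\delta^-(Z)$ and $\delta^+(Z)$. For a vector $x$ and an index set $S$, we write $x(S)=\sum_{i\in S}x_i$.
The \emph{net flow} of $f\in\R^E$ at node $i$ is $\nabla f_i:=f(\delta^-(i))-f(\delta^+(i))$.

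We are given costs $c\in\R^E$, positive capacities $u\in\R^E$, and demands $b\in\R^V$ with $b(V)=0$.\footnote{Infinite capacities can be replaced by finite ones in the usual way, after one Bellman--Ford computation to rule out unboundedness.} The problem is
\begin{equation}\tag{P}\label{P}
\begin{aligned}
\min\quad & c^\top f\\
\text{s.t.}\quad \nabla f_i&=b_i\quad\forall i\in V\\
0\le f&\le u.
\end{aligned}
\end{equation}
An \emph{operation} is an addition, subtraction, multiplication, division or comparison, or the drawing of a random integer from a range of polynomial size.

\begin{theorem}\label{thm:main}
There is a randomized algorithm that finds an optimal solution to \eqref{P}, or correctly reports that \eqref{P} is infeasible, using $\tO((mn)^{5/4})$ operations in expectation. For rational input, all numbers it computes have size polynomial in the size of the input.
\end{theorem}

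\begin{theorem}\label{thm:int}
If the capacities and demands are integers of absolute value at most $U$, then \eqref{P} can be solved for arbitrary real costs using $\tO(m^{3/2}n^{1/2}\log(2U))$ operations in expectation.
\end{theorem}

\paragraph{Interval instances.}
In auxiliary instances, the flow on arc $e$ is restricted to a nonempty closed interval $[\ell_e,u_e]$ with at least one finite endpoint.
The arc is \emph{frozen} if $\ell_e=u_e$.
By deleting frozen arcs, reversing arcs with $\ell_e=-\infty$, shifting the lower bounds to zero and adjusting the demands, we obtain an equivalent instance with intervals $[0,u_e]$, where possibly $u_e=\infty$. We call this the \emph{normal form}.

A \emph{pseudoflow} is a vector $f$ with $f_e\in[\ell_e,u_e]$ for all $e$.
Node $i$ has an \emph{excess} if $\nabla f_i>b_i$ and a \emph{deficit} if $\nabla f_i<b_i$. The total excess equals the total deficit, and is denoted by
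\[
\Ex(f):=\tfrac12\sum_{i\in V}|\nabla f_i-b_i|.
\]
Thus $f$ is a feasible flow exactly if $\Ex(f)=0$.
The \emph{residual graph} of $f$ contains $e$, with cost $c_e$, if $f_e<u_e$. It contains the reverse of $e$, with cost $-c_e$, if $f_e>\ell_e$.
An arc with $\ell_e<f_e<u_e$ is \emph{interior}, and $f$ is \emph{acyclic} if its interior arcs form a forest in the undirected sense.

\paragraph{Fitting pairs and safety.}
A \emph{potential} is a vector $\pi\in\R^V$. The \emph{reduced cost} of an arc $e=ij$ is $c^\pi_e:=c_e+\pi_i-\pi_j$. Our terminology follows~\cite{OV}.

\begin{definition}
A pseudoflow $f$ \emph{fits $\pi$ on $e$} if $c^\pi_e>0$ implies $f_e=\ell_e$, and $c^\pi_e<0$ implies $f_e=u_e$. If this holds on every arc, then $f$ \emph{fits} $\pi$, and $(f,\pi)$ is a \emph{fitting pair}.
\end{definition}

Equivalently, all residual arcs of $f$ have nonnegative reduced cost. By complementary slackness, a feasible flow is optimal if and only if it fits some potential.

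\begin{definition}
The \emph{deficiency} of a potential $\pi$ is $\Def(\pi):=\min\{\Ex(f): f\text{ fits }\pi\}$, or $\infty$ if no pseudoflow fits $\pi$. We call $\pi$ \emph{$\Delta$-safe} if $\Def(\pi)\le\Delta$.
\end{definition}

The first lemma is a form of Hoffman's circulation theorem. Let $[\ell^\pi_e,u^\pi_e]$ be the set of values of $f_e$ that fit $\pi$ on $e$. The deficiency is finite exactly if all these sets are nonempty.

\begin{lemma}\label{lem:cut}
If $\Def(\pi)<\infty$, then
\begin{equation}\label{eq:cut}
\Def(\pi)=\max_{Z\subseteq V}\ \bigl(b(Z)-u^\pi(\delta^-(Z))+\ell^\pi(\delta^+(Z))\bigr).
\end{equation}
An acyclic $f$ fitting $\pi$ with $\Ex(f)=\Def(\pi)$ can be found in $\tO(mn)$ operations. If the demands and all finite bounds are multiples of $\sigma$, then so are the values of $f$.
\end{lemma}
\begin{proof}
For any $f'$ fitting $\pi$, the term for $Z$ in \eqref{eq:cut} is at most $b(Z)-\nabla f'(Z)\le\Ex(f')$.

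For the converse, start with a pseudoflow that fits $\pi$ and has each value at a finite bound. Send a maximum flow from the excesses to the deficits along residual arcs of zero reduced cost; this takes $O(mn\log n)$ operations~\cite{ST}. Let $f$ be the result, and let $Z$ be the set of nodes that can still reach a deficit along such arcs. Then $Z$ contains every node with a deficit and no node with an excess. Moreover, $f=u^\pi$ on $\delta^-(Z)$ and $f=\ell^\pi$ on $\delta^+(Z)$. Hence the term for $Z$ equals $\Ex(f)$.

To make $f$ acyclic, insert the interior arcs one by one into a forest. Whenever an undirected cycle appears, push flow around it until an arc reaches a bound; this happens in at least one of the two directions. Interior arcs have zero reduced cost, so $f$ still fits $\pi$. This takes $O(n)$ operations per arc. All steps preserve multiples of $\sigma$.
\end{proof}

The \emph{sign pattern} of $\pi$ is the vector of signs of $(c^\pi_e)_{e\in E}$. We recall the standard bound on the number of faces of a hyperplane arrangement.

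\begin{lemma}\label{lem:patterns}
There are at most $(2m+1)^n$ sign patterns.
\end{lemma}
\begin{proof}
Let $F(m,n)$ be the largest number of sign vectors of $m$ affine functions on $\R^n$, so that $F(0,n)=F(m,0)=1$. The first $m-1$ functions partition $\R^n$ into convex classes. The last function splits a class into at most three parts. It can do so only if it is nonconstant and its zero set, a hyperplane, meets the class. Therefore $F(m,n)\le F(m-1,n)+2F(m-1,n-1)$, and the claim follows by induction.
\end{proof}

We also need a proximity bound, of the kind underlying~\cite{Tardos,Orlin}, for a flow that fails to fit on some arcs.

\begin{lemma}\label{lem:prox}
Consider an instance with a unique optimal flow $f^*$. Let $g$ be a pseudoflow, let $\rho$ be a potential, and let $F$ be the set of arcs on which $g$ does not fit $\rho$. Then
\[
\|g-f^*\|_\infty\le \Ex(g)+\sum_{e\in F}|g_e-f^*_e|.
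\]
\end{lemma}
\begin{proof}
Decompose $f^*-g$ into flows on simple paths and cycles of the residual graph of $g$, each using an arc $e$ only in the direction given by the sign of $f^*_e-g_e$. The paths run from excesses to deficits and have total value $\Ex(g)$.

Suppose one of the cycles avoids $F$. Its arcs have nonnegative reduced cost with respect to $\rho$, so it has nonnegative cost. Subtracting it from $f^*$ gives a different feasible flow of no greater cost, contradicting uniqueness. Thus every cycle meets $F$, and the cycles have total value at most $\sum_{e\in F}|g_e-f^*_e|$. No arc carries more than the total value of all paths and cycles.
\end{proof}

Orlin's algorithm is faster when few arcs have finite capacity. We use it in the following form.

\begin{theorem}[Orlin~\cite{Orlin}]\label{thm:orlin}
Consider an instance in normal form that has an optimal solution, with $n$ nodes and $m$ arcs, of which $k$ have finite capacity. There is a strongly polynomial algorithm that finds an optimal flow and a potential that it fits in $\tO((n+k)m)$ operations. Costs are only added, subtracted and compared.
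\end{theorem}

\paragraph{Initial assumptions.}
Until Section~\ref{sec:assumptions}, the instance $\cI$ to be solved has intervals $[0,u_e]$ with $u_e>0$, and satisfies the following.
\begin{itemize}
\item[$(\star)$] For some node $r$, there are \emph{auxiliary arcs} $ri$ and $ir$ for every $i\ne r$, with infinite capacity and positive cost. They form the set $E_0$ and are counted in $m$. All other capacities are finite.
\end{itemize}
In particular, $\cI$ has an optimal solution, and the zero potential has finite deficiency. The second assumption is used only where we say so.
\begin{itemize}
\item[$(\star\star)$] $\cI$ has a unique optimal flow $f^*$.
\end{itemize}
Note that $f^*$ is then acyclic, since flow could be pushed in either direction around a cycle of interior arcs.

\section{The minimum cost flow algorithm}\label{sec:alg}

\subsection{Technical overview}\label{sec:overview}
Orlin's algorithm passes through a decreasing sequence of scales. An arc is negligible while the scale is far above its capacity. Once the scale is far below its capacity, at most one of its two bounds still matters. In between, the arc causes $O(\log n)$ augmentations, each requiring a shortest path computation in the whole graph. This gives $\tO(m)$ augmentations at a cost of $\tO(m)$ each. We have one way of reducing each of these two factors.

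\begin{itemize}
\item \emph{Fewer augmentations.} Suppose that $k\gg n$ arcs have comparable capacities. When the Edmonds--Karp algorithm halves its unit of flow, each of these arcs may gain a unit of capacity, and $k$ augmentations may be needed. We round the capacities up or down at random instead, and discard the flow between phases. For a fixed sign pattern and a fixed cut, the rounding errors in \eqref{eq:cut} largely cancel. By Lemma~\ref{lem:patterns}, every potential loses only $\tO(\sqrt{kn})$ units of safety, and so this many augmentations suffice.

\item \emph{Cheaper augmentations.} Suppose instead that the capacities are spread over many scales. Then most of the work in a shortest path computation may be spent on large arcs whose flow sits at a bound. Few of these arcs need to move at the current scale. One that does is interior for $f^*$, and its distance from the bound is of the order of the current scale. There are fewer than $n$ interior arcs over all scales together. If $d$ of them belong to the current scale, we find them by solving $\tO(d)$ instances that each contain only $\tO(nd)$ randomly chosen large arcs.
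\end{itemize}

The flows computed for these sampled instances need not be feasible, and need not fit any potential in the whole network. We use them only as proxies, from which we extract a potential whose safety can be tested directly.

Several ingredients have well-known origins. The sampling of large arcs is Clarkson's reweighting method~\cite{Clarkson}, analysed with an $\varepsilon$-net argument~\cite{HW}. The point to note is that the number of rounds depends on $d$, although the dimension is $n$. Solving a randomly thinned network and then repairing the result by augmenting paths goes back to Karger's work on undirected flows~\cite{Karger}. Grouping scales so that each arc is of medium size only a constant number of times is a device from~\cite{Orlin13}.

\subsection{Scaling with random rounding}\label{sec:scaling}
Our first subroutine takes an instance in normal form that contains the auxiliary arcs, a potential $\pi$ of finite deficiency, and a precision $\eta>0$. Suppose the instance has $m'$ arcs, of which $k$ have finite capacity. Let $\Gamma\ge1$ be such that all finite capacities and all $|b_i|$ are at most $\Gamma\eta$.

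Let $L$ be the least integer with $2^L\ge 2m'\Gamma$, and let $\sigma_j:=2^j\eta$ for $0\le j\le L$. We define an instance $(u^j,b^j)$ for every $j$, all of whose finite data are multiples of $\sigma_j$.
\begin{itemize}
\item Infinite capacities stay infinite. For the others, $u^0_e:=\eta\lfloor u_e/\eta\rfloor$. If $u^j_e$ is a multiple of $\sigma_{j+1}$, then $u^{j+1}_e:=u^j_e$. Otherwise $u^{j+1}_e:=u^j_e\pm\sigma_j$, with an independent uniformly random sign.
\item We obtain $b^j$ by rounding each $b_i$ up or down to a multiple of $\sigma_j$, in such a way that $b^j(V)=0$.
\end{itemize}
No floor operation is required. All roundings can be read off from the binary digits of the integer parts of $u_e/\eta$ and $|b_i|/\eta$, which we find with $O(L)$ operations per number.

\begin{algorithm}[ht]
\caption{\textsc{Random-Scaling}}\label{alg:scaling}
\begin{algorithmic}[1]
\Require An instance as above, a potential $\pi$ of finite deficiency, and $\eta>0$.
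\Ensure A $(k+n)\eta$-safe potential.
\State Generate $(u^j,b^j)$ for $j=0,1,\dots,L$; set $\rho\gets\pi$.
\For{$j=L,L-1,\dots,0$}
  \State Find $g$ fitting $\rho$ in $(u^j,b^j)$ with least total excess, by Lemma~\ref{lem:cut}.
  \While{$\Ex(g)>0$ in $(u^j,b^j)$}
    \State Compute reduced cost distances in the residual graph from a node with an excess.
    \State Add these distances to $\rho$.
    \State Send $\sigma_j$ units along a shortest path to a node with a deficit.
  \EndWhile
\EndFor
\State \Return $\rho$.
\end{algorithmic}
\end{algorithm}

Algorithm~\ref{alg:scaling} solves these instances from the coarsest to the finest. The following lemma is proved in Section~\ref{sec:aug}.

\begin{lemma}\label{lem:scaling}
\textsc{Random-Scaling} returns a $(k+n)\eta$-safe potential, using
\[
\tO\bigl((n+\sqrt{kn})\,m'\log(2\Gamma)\bigr)
\]
operations in expectation. If all finite capacities and all demands are multiples of $\eta$, then the potential is $0$-safe.
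\end{lemma}

\subsection{The overall algorithm}
If $m<n^{5/3}$, then $m^2<(mn)^{5/4}$ and we simply run Orlin's algorithm. So assume $m\ge n^{5/3}$, and also $m\ge 8$. Let
\[
K:=\lceil m^{3/4}n^{-1/4}\rceil,\qquad\text{so that}\qquad n\le K\le m .
\]
The algorithm maintains a number $\Delta$ and a $\Delta$-safe potential $\pi$. Initially $\pi=0$ and $\Delta=\Def(0)$. As long as $\Delta>0$, it performs a \emph{stage}, which produces a new potential and a smaller $\Delta$. When $\Delta=0$, Lemma~\ref{lem:cut} yields an optimal flow.

\paragraph{The local instance.}
A stage begins by computing an acyclic $f$ fitting $\pi$ with $\Ex(f)\le\Delta$. Among the capacities that are at most $2\Delta$, counted with multiplicity, let $\lambda$ be the $K$-th largest. If there are fewer than $K$ of them, let $\lambda:=0$. Set
\[
\eta:=\min\{\lambda,\ \Delta/m^9\}.
\]
The stage is \emph{narrow} if $\eta=\lambda$, and \emph{wide} otherwise. Its goal is an $m^4\eta$-safe potential.

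We split $E\setminus E_0$ into small, huge and working arcs:
\[
S:=\{e: u_e\le\eta\},\qquad
H:=\{e: 2\Delta<u_e<\infty,\ f_e\in\{0,u_e\}\},\qquad
W:=E\setminus(E_0\cup S\cup H).
\]
The \emph{local instance} $\cJ$ has the costs and demands of $\cI$, and the following intervals.
\begin{center}
\begin{tabular}{ll}
$e\in S$: & $[0,u_e]$;\\
$e\in H$: & $[0,\infty)$ if $f_e=0$, and $(-\infty,u_e]$ if $f_e=u_e$;\\
$e\in W$: & $[0,u_e]\cap[f_e-2\Delta,f_e+2\Delta]$;\\
$e\in E_0$: & $[\max\{0,f_e-2\Delta\},\infty)$.
\end{tabular}
\end{center}
For $R\subseteq H$, let $\cJ(R)$ arise from $\cJ$ by freezing every arc $e\in S\cup(H\setminus R)$ at the value $f_e$. The pair $(f,\pi)$ is fitting in each $\cJ(R)$, and the auxiliary arcs make $\cJ(R)$ feasible. Hence $\cJ(R)$ has an optimal solution.

Let $k:=|W|+2n$. Then $\cJ(R)$ has at most $k+|R|$ arcs that are not frozen. Among these, only the arcs of $W$ have two finite bounds.

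\paragraph{Two subroutines.}
The subroutine \textsc{Solve}$(R)$ first computes a potential $\rho$ for the normal form of $\cJ(R)$. In a narrow stage it uses Orlin's algorithm. In a wide stage it uses \textsc{Random-Scaling}, with initial potential $\pi$ and precision $\eta$. It then applies Lemma~\ref{lem:cut} to this normal form to find an acyclic pseudoflow of least total excess fitting $\rho$. It returns $(g,\rho)$, where $g$ is the corresponding pseudoflow of $\cJ(R)$.

The subroutine \textsc{Certify}$(g)$ tries to turn a vector $g\in\R^E$ into a potential for $\cI$. Let $\theta:=4m^2\eta$. Form the graph that contains $e$, with cost $c_e$, whenever $u_e-g_e>\theta$, and contains the reverse of $e$, with cost $-c_e$, whenever $g_e>\theta$. Here $u_e$ is the capacity in $\cI$. Use the Bellman--Ford algorithm to look for a potential $\pi'$ under which all these arcs have nonnegative reduced cost. If one is found, compute its deficiency in $\cI$, and return $\pi'$ if it is $m^4\eta$-safe. In every other case, \textsc{Certify} fails.

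Algorithm~\ref{alg:stage} describes a stage. The parameter $d$ is a guess for the number of huge arcs that have to move. The subroutine \textsc{Select}$(d)$, given next, searches for them.

\begin{algorithm}[ht]
\caption{\textsc{Stage}}\label{alg:stage}
\begin{algorithmic}[1]
\Require $\Delta>0$ and a $\Delta$-safe potential $\pi$.
\Ensure A new potential and a new value of $\Delta$.
\State Compute $f$, $\eta$, $S$, $H$, $W$ and $k$; set $d\gets1$.
\While{$d(k+nd)\le m$}
  \State $(g,\rho)\gets\textsc{Solve}(\textsc{Select}(d))$.
  \If{\textsc{Certify}$(g)$ returns a potential $\pi'$} \Return $(\pi',m^4\eta)$.
  \EndIf
  \State $d\gets2d$.
\EndWhile
\State $(g,\rho)\gets\textsc{Solve}(H)$.\label{line:all}
\If{\textsc{Certify}$(g)$ returns a potential $\pi'$} \Return $(\pi',m^4\eta)$.
\EndIf
\State Stop the entire algorithm, and solve $\cI$ by Orlin's algorithm.\label{line:abort}
\end{algorithmic}
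\end{algorithm}

\subsection{Selecting the huge arcs}
For a potential $\rho$, define the set of \emph{violated} huge arcs as
\[
X(\rho):=\{e\in H: f\text{ does not fit }\rho\text{ on }e\}.
\]
It consists of the huge arcs with $f_e=0$ and $c^\rho_e<0$, and those with $f_e=u_e$ and $c^\rho_e>0$. If $\rho$ is returned by \textsc{Solve}$(R)$, then
\begin{equation}\label{eq:miss}
X(\rho)\cap R=\emptyset,
\end{equation}
because no value in the half-line of a violated arc fits $\rho$.

Let $\Lambda:=\lceil\log_2(4m+2)\rceil$. Algorithm~\ref{alg:select} samples huge arcs according to weights, and increases the weights of the violated ones. It does not test which of its rounds were successful, as that would be too expensive. Instead, it collects the huge arcs that moved in any accepted round.

\begin{algorithm}[ht]
\caption{\textsc{Select}$(d)$}\label{alg:select}
\begin{algorithmic}[1]
\If{$H=\emptyset$} \Return $\emptyset$.
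\EndIf
\State $R^*\gets\emptyset$; $\omega_e\gets1$ for all $e\in H$.
\Repeat
  \State Form $R$ by $4dn\Lambda$ independent draws from $H$, with probabilities proportional to $\omega$.
  \State $(g,\rho)\gets\textsc{Solve}(R)$.
  \If{$\omega(X(\rho))\le\omega(H)/(4d)$}\Comment{\emph{The round is accepted}}
    \State $\omega_e\gets2\omega_e$ for all $e\in X(\rho)$.
    \State $R^*\gets R^*\cup\{e\in H:g_e\ne f_e\}$.
  \EndIf
\Until{$2d\Lambda$ rounds have been accepted}
\State \Return $R^*$.
\end{algorithmic}
\end{algorithm}

\section{Analysis}\label{sec:analysis}
This section establishes the following bound.

\begin{theorem}\label{thm:alg}
Under $(\star)$, the algorithm returns an optimal flow using $\tO(m^2)$ operations in expectation. If $(\star\star)$ also holds, then it uses $\tO((mn)^{5/4})$ operations in expectation.
\end{theorem}

The correctness of the output is immediate, since \textsc{Certify} tests the safety of each new potential in $\cI$ itself. It remains to bound the running time. We analyse \textsc{Random-Scaling} in Section~\ref{sec:aug}, and show in Section~\ref{sec:success} that a stage ends once $d$ is large enough. Sections~\ref{sec:work} and~\ref{sec:sum} add up the work.

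\subsection{Bounding the number of augmentations}\label{sec:aug}
We use the notation of Section~\ref{sec:scaling}, and write $\Def(\rho;u,b)$ for the deficiency with capacities $u$ and demands $b$. It is finite exactly if $c^\rho_e\ge0$ on all arcs of infinite capacity, a condition that is the same for all $j$. In normal form, the term for $Z$ in \eqref{eq:cut} reads
\begin{equation}\label{eq:term}
b(Z)-\sum_{e\in\delta^-(Z):\ c^\rho_e\le0}u_e+\sum_{e\in\delta^+(Z):\ c^\rho_e<0}u_e .
\end{equation}
Hence the deficiency changes by at most the $\ell_1$-norm of any change in the demands and finite capacities. For our random changes, it does much better.

\begin{lemma}\label{lem:round}
For each $0\le j<L$, there is a random variable $Y_j$ with $\mathbb{E}[Y_j]=O(\sqrt{kn\log n})$ such that
\[
\Def(\rho;u^j,b^j)\le\Def(\rho;u^{j+1},b^{j+1})+(Y_j+3n)\sigma_j
\]
holds for all potentials $\rho$ of finite deficiency simultaneously.
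\end{lemma}
\begin{proof}
Since $\|b^j-b^{j+1}\|_1\le n\sigma_j+n\sigma_{j+1}=3n\sigma_j$, we need only consider the capacities.
Condition on $u^j$. Then $u^{j+1}_e-u^j_e=\xi_e\sigma_j$ on at most $k$ arcs, with independent uniform signs $\xi_e$, and the other capacities do not change.

Whether \eqref{eq:term} equals $-\infty$ does not depend on $j$. If it is finite, then replacing $u^j$ by $u^{j+1}$ changes it by $\sigma_j\sum_e a_e\xi_e$. The vector $a$ has entries in $\{-1,0,1\}$, and is determined by $Z$ and the sign pattern of $\rho$. By Lemma~\ref{lem:patterns}, at most $N:=2^n(2m'+1)^n$ vectors $a$ arise. Let $Y_j$ be the maximum of $|\sum_e a_e\xi_e|$ over them. The claimed inequality follows from \eqref{eq:cut}.

For $s>0$, Jensen's inequality and $\cosh s\le e^{s^2/2}$ give
\[
e^{s\mathbb{E}[Y_j]}\le\mathbb{E}\bigl[e^{sY_j}\bigr]\le 2Ne^{ks^2/2}.
\]
Optimizing over $s$ yields $\mathbb{E}[Y_j]\le\sqrt{2k\ln(2N)}$.
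\end{proof}

The uniformity over $\rho$ is essential, because the potential that starts phase $j$ depends on the random signs.

\begin{proof}[Proof of Lemma~\ref{lem:scaling}]
The inner loop of Algorithm~\ref{alg:scaling} is the successive shortest path method. The auxiliary arcs make every node reachable. The pair $(g,\rho)$ remains fitting, and all values of $g$ remain multiples of $\sigma_j$. Each augmentation reduces the total excess by $\sigma_j$. So phase $j$ performs $\Def(\rho;u^j,b^j)/\sigma_j$ augmentations, where $\rho$ is its initial potential, and ends with a potential that is $0$-safe for $(u^j,b^j)$.

By Lemma~\ref{lem:round}, a phase $j<L$ performs at most $Y_j+3n$ augmentations.
For phase $L$, consider the pseudoflow that saturates the arcs of negative reduced cost and is zero elsewhere. Its total excess is at most the sum of the finite $u^L_e$ plus $\|b^L\|_1/2$. Since $\mathbb{E}[u^L_e]=u^0_e\le\Gamma\eta$, the expected value is at most
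\[
k\Gamma\eta+n(\Gamma\eta+\sigma_L)/2\le(n+1)\sigma_L .
\]
Thus each of the $L+1$ phases has $\tO(n+\sqrt{kn})$ augmentations in expectation. Each augmentation takes $\tO(m')$ operations with Dijkstra's algorithm, and each phase makes one use of Lemma~\ref{lem:cut}. This gives the running time.

Finally, the output is $0$-safe for $(u^0,b^0)$. Passing to $(u,b)$ changes $k$ capacities and $n$ demands by less than $\eta$ each. It changes nothing if they were multiples of $\eta$.
\end{proof}

\subsection{When a stage succeeds}\label{sec:success}
Fix a stage. We begin with the guarantees of \textsc{Solve}. Let
\[
a:=\begin{cases}k&\text{if the stage is narrow,}\\ \sqrt{kn}&\text{if the stage is wide.}\end{cases}
\]
Note that $n\le a\le k$.

\begin{lemma}\label{lem:solve}
\textsc{Solve}$(R)$ returns a fitting pair $(g,\rho)$ of $\cJ(R)$ with $\Ex(g)\le m\eta$, such that $g_e\ne f_e$ for fewer than $n$ arcs of $H$. It uses $\tO(a(k+|R|)+m)$ operations in expectation.
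\end{lemma}
\begin{proof}
In a narrow stage, Theorem~\ref{thm:orlin} gives the time bound and $\Ex(g)=0$.

In a wide stage, $\eta=\Delta/m^9$. In the normal form of $\cJ(R)$, all finite capacities and all values of $f$ are at most $4\Delta$. As $\Ex(f)\le\Delta$, the demands of the normal form are at most $5m\Delta$ in absolute value. So Lemma~\ref{lem:scaling} applies with $\Gamma=5m^{10}$. It gives the time bound, and $\Ex(g)\le(|W|+n)\eta\le m\eta$, where we use $|E_0|\ge n$.

A huge arc with $g_e\ne f_e$ belongs to $R$ and is interior for $g$. Such arcs form a forest.
\end{proof}

For the rest of this subsection, assume $(\star\star)$. Lemma~\ref{lem:prox}, applied to $(f,\pi)$ in $\cI$, gives
\begin{equation}\label{eq:close}
\|f-f^*\|_\infty\le\Delta .
\end{equation}
For each arc $e$, the intervals in $\cI$ and in $\cJ$ have the same intersection with $[f_e-2\Delta,f_e+2\Delta]$. By \eqref{eq:close}, the two instances therefore coincide in a neighbourhood of $f^*$. By convexity, $f^*$ is also the unique optimal flow of $\cJ$.

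\begin{lemma}\label{lem:local}
Let $(g,\rho)$ be returned by \textsc{Solve}$(R)$, and let $\alpha\ge\eta$. If $|f^*_e-f_e|\le\alpha$ for all $e\in X(\rho)$, then $\|g-f^*\|_\infty\le2m\alpha$.
\end{lemma}
\begin{proof}
View $g$ as a pseudoflow of $\cJ$. It can fail to fit $\rho$ only on arcs that were frozen in $\cJ(R)$, and thus only on $S\cup X(\rho)$. On all these arcs, $g_e=f_e$ and $|f_e-f^*_e|\le\alpha$; for $e\in S$, this is because $u_e\le\eta$. Lemma~\ref{lem:prox} gives $\|g-f^*\|_\infty\le m\eta+m\alpha$.
\end{proof}

\begin{lemma}\label{lem:certify}
If $\|g-f^*\|_\infty\le\theta$, then \textsc{Certify}$(g)$ returns a potential.
\end{lemma}
\begin{proof}
Every arc of the graph built by \textsc{Certify} is a residual arc of $f^*$ in $\cI$. The graph therefore has no negative cycle, and a potential $\pi'$ is found.

If $c^{\pi'}_e>0$, then the reverse of $e$ is not in the graph. So $g_e\le\theta$, and $f^*_e\le2\theta$. Likewise, $c^{\pi'}_e<0$ implies $u_e-f^*_e\le2\theta$. We can thus make $f^*$ fit $\pi'$ by changing each value by at most $2\theta$. This shows $\Def(\pi')\le2m\theta=8m^3\eta\le m^4\eta$.
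\end{proof}

We call the following huge arcs \emph{critical} for the stage:
\[
B:=\{e\in H:|f^*_e-f_e|>\eta\}.
\]
The algorithm does not know this set.

\begin{lemma}\label{lem:success}
An iteration of the loop in Algorithm~\ref{alg:stage} with $d\ge|B|$ ends the stage. Line~\ref{line:abort} is never reached.
\end{lemma}
\begin{proof}
If $R=H$, then $X(\rho)=\emptyset$ by \eqref{eq:miss}. Lemma~\ref{lem:local} with $\alpha=\eta$ and Lemma~\ref{lem:certify} show that \textsc{Certify} succeeds. This proves the second claim, and also the first if $H=\emptyset$.

Now let $H\ne\emptyset$ and $d\ge|B|$. An accepted round of \textsc{Select}$(d)$ multiplies the total weight by at most $1+1/(4d)$. So at all times,
\begin{equation}\label{eq:weight}
\omega(H)\le m\Bigl(1+\frac1{4d}\Bigr)^{2d\Lambda}\le me^{\Lambda/2}<m2^\Lambda .
\end{equation}
If $X(\rho)$ met $B$ in all $2d\Lambda$ accepted rounds, then the weight of some critical arc would be doubled at least $2\Lambda$ times. By \eqref{eq:weight}, this would give $4^\Lambda<m2^\Lambda$, contradicting the choice of $\Lambda$.

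Hence $X(\rho)\cap B=\emptyset$ in some accepted round. By Lemma~\ref{lem:local} with $\alpha=\eta$, the pseudoflow $g$ of that round satisfies $\|g-f^*\|_\infty\le2m\eta$. Every huge arc with $|f^*_e-f_e|>2m\eta$ then has $g_e\ne f_e$, and is put into $R^*$.

Let $(\hat g,\hat\rho)$ be returned by \textsc{Solve}$(R^*)$. By \eqref{eq:miss}, no arc of $X(\hat\rho)$ lies in $R^*$. Thus Lemma~\ref{lem:local} applies with $\alpha=2m\eta$, and gives $\|\hat g-f^*\|_\infty\le4m^2\eta=\theta$. By Lemma~\ref{lem:certify}, the stage ends.
\end{proof}

\subsection{Bounding the work per stage}\label{sec:work}

\begin{lemma}\label{lem:iteration}
An iteration of the loop in Algorithm~\ref{alg:stage} uses $\tO(ad(k+nd)+mn)$ operations in expectation.
\end{lemma}
\begin{proof}
Consider a round of \textsc{Select}$(d)$, and condition on the earlier rounds. The set $X(\rho)$ is determined by the sign pattern of $\rho$, so there are at most $(2m+1)^n$ possibilities for it. By \eqref{eq:miss}, the round can be rejected only if $R$ misses one of these sets that has weight above $\omega(H)/(4d)$. This has probability at most
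\[
(2m+1)^n\Bigl(1-\frac1{4d}\Bigr)^{4dn\Lambda}\le(2m+1)^n\,2^{-n\Lambda}\le\frac12 .
\]
The expected number of rounds is therefore at most $4d\Lambda$.

The weights are polynomially bounded integers by \eqref{eq:weight}, which does not rely on $(\star\star)$. So $R$ can be drawn in $\tO(m+nd)$ operations. By Lemma~\ref{lem:solve}, a round takes $\tO(a(k+nd)+m)$ operations in expectation. The same lemma gives $|R^*|\le2dn\Lambda$, so this bound also covers \textsc{Solve}$(R^*)$. \textsc{Certify} takes $\tO(mn)$ operations. Finally, the loop condition implies $d\le m/n=O(n)$, and thus $dm=O(mn)$.
\end{proof}

\begin{lemma}\label{lem:stage}
Not counting line~\ref{line:abort}, a stage uses $\tO(am)$ operations in expectation. Under $(\star\star)$, with $D:=\max\{1,|B|\}$, it uses
\[
\tO\bigl(a\min\{m,\ D(k+nD)\}+mn\bigr)
\]
operations in expectation.
\end{lemma}
\begin{proof}
There are $O(\log m)$ iterations, each with $d(k+nd)\le m$. Line~\ref{line:all} takes $\tO(am)$ operations in expectation, and the setup and the last call to \textsc{Certify} take $\tO(mn)$. Since $a\ge n$, the first bound follows from Lemma~\ref{lem:iteration}.

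Under $(\star\star)$, let $\bar d<2D$ be the least power of two that is at least $D$. By Lemma~\ref{lem:success}, all iterations have $d\le\bar d$. Line~\ref{line:all} is reached only if $\bar d(k+n\bar d)>m$, in which case $m=O(D(k+nD))$. The second bound follows.
\end{proof}

\subsection{Summing over the stages}\label{sec:sum}
Let $\tau$ be the number of stages, and use a subscript $t$ for the quantities of stage $t$. The bounds in the next lemma hold for every outcome of the random choices.

\begin{lemma}\label{lem:sums}
We have $\tau=O(m/K)$ and $\sum_t k_t=O(m)$. In a narrow stage, $k_t=O(K)$. Under $(\star\star)$, we also have $\sum_t D_t=O(n)$.
\end{lemma}
\begin{proof}
Every stage but the last has $\eta_t>0$. From $\Delta_{t+1}=m^4\eta_t$ and $\eta_{t+1}\le\Delta_{t+1}/m^9$, we get $\Delta_{t+2}\le\eta_t/m$. Hence $2\Delta_{t+2}<\eta_t$, and every number lies in at most two of the intervals $[\eta_t,2\Delta_t]$.

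If $\eta_t>0$, then $\lambda_t\ge\eta_t>0$. So at least $K$ arcs have their capacity in $[\eta_t,2\Delta_t]$. It follows that $\tau\le2m/K+1$.

An arc of $W_t$ either has its capacity in $(\eta_t,2\Delta_t]$, or is one of the fewer than $n$ interior arcs of the acyclic pseudoflow $f$. Thus $\sum_tk_t\le2m+3n\tau=O(m)$, as $K\ge n$. In a narrow stage, fewer than $K$ capacities lie in $(\eta_t,2\Delta_t]$, and so $k_t\le K+3n$.

Now assume $(\star\star)$, and let $e\in B_t$. Then $f_e\in\{0,u_e\}$ and $u_e>2\Delta_t$. Together with \eqref{eq:close}, this gives
\[
\min\{f^*_e,\,u_e-f^*_e\}=|f^*_e-f_e|\in(\eta_t,\Delta_t].
\]
The left side is positive and does not depend on $t$. So $e$ is interior for $f^*$, and it is critical in at most two stages. Since $f^*$ is acyclic, $\sum_tD_t\le2n+\tau$. Finally, $\tau=O(m/n)=O(n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
Lemma~\ref{lem:stage} bounds the expected work of a stage given its history, in terms of quantities that are fixed when the stage has been set up. It suffices to bound the sum of these estimates for every history.

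Without $(\star\star)$, the sum is $\tO(m\sum_tk_t)=\tO(m^2)$. Line~\ref{line:abort} adds another $\tO(m^2)$.

Assume now $(\star\star)$. The terms $mn$ contribute $O(m^2n/K)=O((mn)^{5/4})$ in total.

In a narrow stage, $a=k=O(K)$. Since $\min\{m,nD^2\}\le D\sqrt{mn}$, we have
\[
a\min\{m,D(k+nD)\}=O\bigl(DK^2+DK\sqrt{mn}\bigr).
\]
By Lemma~\ref{lem:sums}, these terms sum to
\[
O\bigl(nK^2+Km^{1/2}n^{3/2}\bigr)=O\bigl(m^{3/2}n^{1/2}+(mn)^{5/4}\bigr).
\]

In a wide stage, $a=\sqrt{kn}$. Using $\min\{m,y\}\le m^{3/4}y^{1/4}$, we have
\[
a\min\{m,Dk+nD^2\}\le m^{3/4}n^{1/2}\,k^{3/4}D^{1/4}+m^{3/4}n^{3/4}\,k^{1/2}D^{1/2}.
\]
H\"older's inequality and Lemma~\ref{lem:sums} give
\[
\sum_tk_t^{3/4}D_t^{1/4}=O(m^{3/4}n^{1/4})\qquad\text{and}\qquad\sum_tk_t^{1/2}D_t^{1/2}=O(m^{1/2}n^{1/2}).
\]
The wide stages therefore contribute $O(m^{3/2}n^{3/4}+(mn)^{5/4})$.

As $m=O(n^2)$, we have $m^{3/2}n^{3/4}=O((mn)^{5/4})$, which completes the proof.
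\end{proof}

\section{Enforcing the assumptions}\label{sec:assumptions}
We now turn to an arbitrary instance of \eqref{P}.

\paragraph{Auxiliary arcs.}
Choose any node $r$, and add the arcs required by $(\star)$, each with cost $M:=1+\sum_e|c_e|$. This changes $m$ by at most a constant factor.

Suppose the original instance has a feasible flow $f$, and let $g$ be a feasible flow of the new instance that uses an auxiliary arc. A cycle decomposition of $f-g$ contains a simple residual cycle of $g$ that uses an auxiliary arc backwards and none forwards. This cycle has negative cost, so $g$ is not optimal. Consequently, an optimal flow of the new instance either is optimal for \eqref{P}, or uses an auxiliary arc and so proves \eqref{P} infeasible.

\begin{proof}[Proof of Theorem~\ref{thm:int}]
After adding the auxiliary arcs, run \textsc{Random-Scaling} with $\pi=0$, $\eta=1$ and $\Gamma=U$. By Lemma~\ref{lem:scaling}, it returns a $0$-safe potential within the stated bound. Lemma~\ref{lem:cut} then gives an optimal flow.
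\end{proof}

\paragraph{A unique optimum.}
We break ties at random, using the isolation technique of Mulmuley, Vazirani and Vazirani~\cite{MVV}; for flows, see Gamarnik, Shah and Wei~\cite{GSW}. Draw $w_e$ independently and uniformly from $\{1,\dots,2m^2\}$. Replace $c$ by $c+\varepsilon w$, where $\varepsilon$ is a positive infinitesimal. An optimal flow is now one that minimizes $w^\top f$ over the set $P$ of flows that are optimal for $c$.

Our algorithm and its subroutines only add, subtract and compare costs. We can therefore store costs and potentials as lexicographically ordered pairs, at a constant factor overhead. All our arguments remain valid for such costs. In particular, Lemma~\ref{lem:patterns} still holds: pick one potential for each sign pattern, and substitute a sufficiently small real number for $\varepsilon$.

\begin{lemma}\label{lem:isolate}
With probability at least $1-1/m$, the perturbed instance satisfies $(\star\star)$.
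\end{lemma}
\begin{proof}
Call a bound $f_e\ge0$ or $f_e\le u_e$ \emph{ambiguous} if it is tight for one optimal flow and not tight for another. Suppose the optimum is not unique. The optimal flows form a pointed polyhedron, and any of its vertices is the only feasible flow at which all its tight bounds are tight. Hence some bound is ambiguous.

Fix an arc $e$ and all entries of $w$ other than $w_e$. Let $f$ and $f'$ be optimal for the values $w_e<w'_e$, respectively. Adding the two optimality inequalities gives $f'_e\le f_e$. So if some optimal flow has $f_e=0$ for one value of $w_e$, then all optimal flows do for every larger value. The bound $f_e\ge0$ is thus ambiguous for at most one value of $w_e$. The same holds for $f_e\le u_e$, by symmetry. A union bound over at most $2m$ bounds gives failure probability at most $2m/(2m^2)$.
\end{proof}

\paragraph{Running time.}
The output is optimal for every $w$. By Theorem~\ref{thm:alg} and Lemma~\ref{lem:isolate}, the expected number of operations is
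\[
\tO((mn)^{5/4})+\tfrac1m\,\tO(m^2)=\tO((mn)^{5/4}).
\]

\paragraph{Encoding length.}
Let the input be rational. The potential passed to the next stage is computed from scratch by the Bellman--Ford algorithm, so each of its entries is a signed sum of fewer than $n$ costs. The pseudoflow $f$ is computed from this potential and the input by Lemma~\ref{lem:cut}. Each nonzero $\Delta_t$ or $\eta_t$ is an input capacity or the initial deficiency, multiplied by $m^s$ for an integer $s$ with $|s|=O(m)$. All these numbers have polynomial size.

Every call to \textsc{Solve} starts afresh from these numbers. Orlin's algorithm is strongly polynomial. In \textsc{Random-Scaling}, we have $L=O(\log m)$, and each phase has $O(m)$ augmentations for every outcome of the rounding. Its numbers arise from its input by polynomially many additions, subtractions and doublings, and so have polynomial size. The weights in \textsc{Select} are bounded by \eqref{eq:weight}.

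This proves Theorem~\ref{thm:main}.

\section{Conclusions and future research}\label{sec:conclusion}
The natural target is $\tO(mn)$, which would match Orlin's bound for uncapacitated networks. We do not reach it. Our bound is governed by stages with about $\sqrt{m/n}$ critical arcs, for which \textsc{Select} costs as much as using all huge arcs. The cause is that $d$ enters twice, in the number of rounds and in the sample size. Removing one of these factors appears to be the first step towards an improvement for $m\le n^{5/3}$.

We also do not know how to beat Orlin's bound deterministically. Both of our sampling arguments take a union bound over exponentially many sign patterns, which makes a direct derandomization difficult.

Finally, one may ask whether these ideas carry over to generalized flows, where the capacitated bound in~\cite{OV} is likewise obtained by turning every arc into a node. The difficulty is that the relabelled capacities change with the dual solution, so it is not clear in which units they should be rounded.

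\end{document}
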